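\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ent}{Ent}

\title[Logarithmic semisimple symmetry]{On positively curved manifolds with logarithmic semisimple symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
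We prove that a closed, oriented, positively curved $n$--manifold has the rational cohomology of a sphere or a projective space if its isometry group contains a semisimple group of rank at least $8\log_2 n+4$. The same conclusion holds for a torus whose rank is independent of $n$, provided that its finite isotropy groups have bounded $p$--rank for one prime $p$. In both cases, the generalized Hopf conjecture follows for all products.
\end{abstract}

\maketitle

\bigskip

Until recently, spheres and projective spaces were the only closed, simply connected manifolds of dimension above $24$ known to have positive sectional curvature, and no product was known to have it in any dimension. The list is now longer. Recent preprints describe positively curved metrics on $\s^2\times\s^2$ (Brendle--Hung \cite{BH}), on $\s^3\times\s^3$ (Guo--Fang--Lu \cite{GFL}), on $\s^7\times\s^7$ (Li--Petersen \cite{LP}), and on exotic spheres in infinitely many dimensions (Galaz-Garc\'ia \cite{GG}). The generalized Hopf conjecture, which says that no nontrivial product is positively curved, therefore needs an additional hypothesis.

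A central expectation in Grove's symmetry program is that a modest amount of symmetry forces the cohomology of a rank one symmetric space. Grove--Searle \cite{GS} and Wilking \cite{Wil03,Wil06} proved this, and more, when the rank or the dimension of the isometry group grows linearly with the dimension of the manifold $M$. With less symmetry, only part of the cohomology is known. A torus of logarithmic rank controls it in low degrees (see Kennard \cite{Ken14}). Amann and Kennard \cite{AK} showed that such a torus forces $\chi(M)=2$ if $M$ is simply connected and even-dimensional with $b_4(M)=0$. They suggested that $M$ might then be a rational sphere, and that $b_4(M)=1$ might lead to a projective space. A torus of rank at least four determines the rational cohomology of its fixed-point components (see Kennard--Wiemeler--Wilking \cite{KWW1} and Nienhaus \cite{Nie}, and Nienhaus--Wulle \cite{NW} for rank three). To pass from these components to $M$, one has had to assume that the odd Betti numbers vanish \cite{KWW1,Nie} or that the isotropy groups have an odd number of components \cite{KWW2}.

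Our first theorem computes the entire rational cohomology ring from a logarithmic bound, with no assumption on Betti numbers or isotropy groups. We ask instead that the torus action extend to a semisimple group. Call a closed, oriented manifold \emph{rationally standard} if it has the rational cohomology ring of a sphere, a complex projective space, or a quaternionic projective space.

\begin{main}\label{thm:Semisimple}
Let $M^n$ be a closed, oriented manifold with a smooth, almost effective action by a compact, connected, semisimple Lie group $G$ such that
	\[\rank(G)\geq 8\log_2 n+4.\]
If $M$ has a metric of positive sectional curvature that is invariant under a maximal torus of $G$, then $M$ is rationally standard.
\end{main}

Note that only the torus has to act by isometries. Under these assumptions, both suggestions of Amann and Kennard are correct, and $M$ is rationally elliptic if it is simply connected, as Bott's conjecture predicts.

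For a first application, observe that in a rationally standard $n$--manifold, two nonzero classes of degrees between $1$ and $n/2$ always have nonzero product. This fails in a product of manifolds, since the orientation class of the factor of smaller dimension has square zero. It also fails in a connected sum if each summand contributes such a class, which by Poincar\'e duality is the case unless one summand is a rational sphere. This proves the following.

\begin{maincor}\label{cor:Hopf}
Let $N_1$ and $N_2$ be closed, oriented manifolds of positive dimension. Let $M^n$ be either $N_1\times N_2$, or $N_1\# N_2$ with neither summand a rational sphere. Then no positively curved metric on $M$ has a semisimple group of rank at least $8\log_2 n+4$ in its isometry group.
\end{maincor}

The corresponding statements for tori in \cite{AK} concern $N\times N$, and $N\# N$ with $\chi(N)\neq 2$. Here the two manifolds are unrelated, and the dimension may be odd.

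A second way to measure symmetry is by the dimension of the isometry group. Wilking \cite{Wil06} proved that a closed, simply connected, positively curved $n$--manifold is homogeneous or homotopy equivalent to a rank one symmetric space if this dimension is at least $2n-6$. For the semisimple part of the group, and with rational coefficients, the linear bound can be replaced by the square of a logarithm.

\begin{maincor}\label{cor:Degree}
Let $M^n$ be a closed, oriented, positively curved manifold that is not rationally standard. The identity component of its isometry group is finitely covered by the product of a torus and a semisimple group of dimension less than $(8\log_2 n+4)(16\log_2 n+9)$.
\end{maincor}

It remains to consider tori. For these, we obtain the same classification with a bound that does not depend on $n$, unless large finite isotropy groups occur.

\begin{main}\label{thm:Torus}
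For every prime $p$ and every integer $r\geq 0$, there is a number $d(p,r)$ with the following property. Let a torus of dimension at least $d(p,r)$ act effectively by isometries on a closed, oriented, positively curved manifold $M$. If no finite isotropy group contains $\Z_p^{r+1}$, then $M$ is rationally standard.
\end{main}

This applies, for example, if all finite isotropy groups are cyclic, or if their orders are prime to $p$, and the conclusion of Corollary \ref{cor:Hopf} again follows. The case $(p,r)=(2,0)$ is due to Kennard--Wiemeler--Wilking \cite{KWW2}, with a far better constant than ours. Their proof rests on Seymour's classification of regular matroids, which does not apply in the other cases.

As in \cite{Wil03,KWW2}, both proofs proceed by finding fixed-point components of codimension at most $n/4$. The coding bounds used in \cite{Ken14,AK} give codimension close to $n/2$, which is not enough to reach the middle cohomology. For Theorem \ref{thm:Semisimple}, we show instead that the isotropy weights have small Weyl group orbits, and that a weight with a small orbit vanishes on most coroots. For Theorem \ref{thm:Torus}, we bound the Natarajan dimension of the matrix of weights.

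\smallskip

We close with the limits of these results. We do not settle the case of an arbitrary torus of logarithmic rank, and our theorems do not contain the main theorem of \cite{AK}. If the weights of a torus are in general position, no circle has a fixed-point set of small codimension, so a different idea is needed there. The logarithm in Theorem \ref{thm:Semisimple} is also the correct order for our method. Indeed, $\SU(2)^r$ acts on the unit sphere of $(\C^2)^{\otimes r}$, which has dimension $n=2^{r+1}-1$, and every element that acts nontrivially has a fixed-point set of dimension less than $n/2$.

\bigskip\section{Preliminaries}\bigskip

This section contains a criterion for a manifold to be rationally standard (Corollary \ref{cor:Criterion}) and an estimate for root systems that allows us to verify it (Corollary \ref{cor:Coroot}).

Cohomology has rational coefficients. Manifolds other than fixed-point sets are connected, and a point counts as rationally standard. An action is almost effective if its kernel is finite. If $H$ acts on $M$ and fixes $x$, then $M^H_x$ denotes the component of the fixed-point set $M^H$ that contains $x$. If $H$ is a torus of isometries and $M$ is closed and oriented, then $M^H_x$ is a closed, orientable, totally geodesic submanifold of even codimension.

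The curvature assumption enters only through the following known results.

\begin{theorem}\label{thm:Known}
Let $M^n$ be a closed, oriented, positively curved manifold.
	\begin{enumerate}
	\item \textup{(Berger, Sugahara; see \cite{Sug,GS})} If a torus $T$ acts isometrically on $M$, then some isotropy group has dimension at least $\dim(T)-1$.
	\item \textup{(Wilking \cite[Theorem 2.1]{Wil03})} The inclusion of a closed, embedded, totally geodesic submanifold of codimension $k$ is $(n-2k+1)$--connected.
	\item \textup{(Nienhaus \cite[Theorem A]{Nie})} If a four-dimensional torus acts isometrically and almost effectively on $M$, then every component of its fixed-point set is rationally standard.
	\end{enumerate}
\end{theorem}

Part (3) improves \cite[Theorem A]{KWW1}, where the torus has dimension five. It is stated in \cite{Nie} for effective actions, and we may divide by the kernel. The next lemma is a rational version of an argument in \cite{Wil03}.

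\begin{lemma}\label{lem:Lift}
Let $M^n$ be a closed, oriented, positively curved manifold, and let $N\subseteq M$ be a closed, orientable, totally geodesic submanifold of codimension $k\leq n/4$. If $N$ is rationally standard, then so is $M$.
\end{lemma}

\begin{proof}
We may assume $k>0$. By Theorem \ref{thm:Known}(2), the map $H^i(M)\to H^i(N)$ is an isomorphism for $i\leq n-2k$, and hence for $i\leq n/2$. If $N$ is a rational sphere, these groups vanish for $0<i\leq n/2$, and $M$ is a rational sphere by Poincar\'e duality.

Otherwise $H^*(N)$ is generated by a class of degree $e\in\{2,4\}$ with $2e\leq n-k$. This class extends to some $z\in H^e(M)$, and the powers of $z$ span $H^*(M)$ in degrees up to $n/2$. Let $u\in H^k(M)$ be Poincar\'e dual to $N$. Then $z^{(n-k)/e}u\neq 0$. In particular $u\neq 0$, so $e$ divides $k$ and $u$ is a multiple of $z^{k/e}$. Hence $z^{n/e}\neq 0$. By Poincar\'e duality, the powers of $z$ span all of $H^*(M)$.
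\end{proof}

\begin{corollary}\label{cor:Criterion}
Let a torus act isometrically and almost effectively on a closed, oriented, positively curved manifold $M$. Suppose that $\{1\}=T_0\subseteq T_1\subseteq\cdots\subseteq T_l$ are subtori that fix a point $x$, that $\dim(T_l)=4$, and that
	\[\dim M^{T_j}_x\geq \tfrac34\dim M^{T_{j-1}}_x \qquad\text{for } 1\leq j\leq l.\]
Then $M$ is rationally standard.
\end{corollary}

\begin{proof}
The manifold $M^{T_l}_x$ is rationally standard by Theorem \ref{thm:Known}(3). Now apply Lemma \ref{lem:Lift} to the inclusions $M^{T_j}_x\subseteq M^{T_{j-1}}_x$ for $j=l,\ldots,1$.
\end{proof}

We turn to root systems. Let $\ft$ be a real vector space of dimension $s$, and fix a root system that spans $\ft^*$. Denote its Weyl group by $W$, its simple roots by $\alpha_1,\ldots,\alpha_s$, and the corresponding coroots by $h_1,\ldots,h_s\in\ft$. The following lemma adapts the entropy proof of the edge-isoperimetric inequality on the cube (see \cite[Chapter 4]{BLM}).

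\begin{lemma}\label{lem:Entropy}
For every $\lambda\in\ft^*$, we have
	\[\frac{1}{|W\lambda|}\sum_{\mu\in W\lambda}\#\{i : \mu(h_i)\neq 0\}\;\leq\;\log_2|W\lambda|.\]
\end{lemma}

\begin{proof}
Choose $\mu\in W\lambda$ uniformly at random, and write $\mu=\sum c_i\alpha_i$. Let $\Ent$ denote Shannon entropy in base two. By the chain rule, and since conditioning does not increase entropy,
	\[\log_2|W\lambda|=\sum_{i=1}^s \Ent(c_i\mid c_1,\ldots,c_{i-1})\geq\sum_{i=1}^s \Ent(c_i\mid c_j,\ j\neq i).\]
Given the coordinates $c_j$ with $j\neq i$, the point $\mu$ is uniformly distributed on the intersection of $W\lambda$ with a line parallel to $\alpha_i$. The $i$--th term on the right is therefore the expected value of $\log_2|W\lambda\cap(\mu+\R\alpha_i)|$. If $\mu(h_i)\neq0$, this intersection contains two distinct points, namely $\mu$ and its reflection $\mu-\mu(h_i)\alpha_i$. Hence the $i$--th term is at least the probability that $\mu(h_i)\neq 0$. Summing over $i$ proves the lemma.
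\end{proof}

\begin{corollary}\label{cor:Coroot}
Let $L>0$, and assume $s\geq 4L+3$. Let $\Omega$ be a finite multiset in $\ft^*$ such that $|W\lambda|\leq 2^L$ for all $\lambda\in\Omega$. For every subspace $U\subseteq\ft$ of dimension at most three, there is a coroot $h\notin U$ on which at least $\frac34|\Omega|$ of the elements of $\Omega$ vanish.
\end{corollary}

\begin{proof}
For $h\in\ft$, let $f(h)$ be the number of $\lambda\in\Omega$ with $\lambda(h)\neq 0$. If $w$ is uniformly distributed in $W$, then $w^{-1}\lambda$ is uniformly distributed in $W\lambda$. By Lemma \ref{lem:Entropy}, the average of $\sum_i f(wh_i)$ over $w\in W$ is thus at most $L|\Omega|$. Fix $w$ for which this sum is at most $L|\Omega|$. The coroots $wh_i$ form a basis of $\ft$, so at least $s-3\geq 4L$ of them lie outside $U$. One of these satisfies $f(wh_i)\leq|\Omega|/4$.
\end{proof}

\bigskip\section{Proof of Theorem A}\label{sec:Semisimple}\bigskip

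We use three classical facts about a smooth action of a torus $T$ on a closed manifold $Y$ (see \cite{Con}, \cite[Chapter XIII]{Bor}, and \cite{AP}):
	\begin{itemize}
	\item The Euler characteristics of $Y$ and $Y^T$ agree.
	\item (Conner) We have $\sum b_{2i}(Y^T)\leq\sum b_{2i}(Y)$. In particular, the right-hand side bounds the number of components of $Y^T$.
	\item (Borel) If $Y$ is a rational sphere, then
		\[\dim Y-\dim Y^T=\sum_H\left(\dim Y^H-\dim Y^T\right),\]
	where $H$ runs over the subtori of codimension one and $\dim\emptyset=-1$.
	\end{itemize}

Let $M^n$ and $G$ be as in Theorem \ref{thm:Semisimple}, and let $T\subseteq G$ be the maximal torus that preserves the metric. The group $G$ need not have a fixed point, so the isotropy weights need not be invariant under its Weyl group. The following substitute is sufficient. By the weights at a fixed point $x$ of a torus, we mean the $n$ weights of $T_xM\otimes\C$, regarded as real linear forms on the Lie algebra and counted with multiplicity.

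\begin{theorem}\label{thm:SmallOrbits}
There exist a connected, semisimple subgroup $K\subseteq G$ with a maximal torus $T_K\subseteq T$, a point $x\in M^{T_K}$, and a number $L>0$ such that $\rank(K)\geq 4L+3$ and every weight of $T_K$ at $x$ has an orbit of size at most $2^L$ under the Weyl group of $K$.
\end{theorem}

We deduce Theorem \ref{thm:Semisimple} from this at the end of the section.

For a set $\Delta$ of simple roots of $G$, let $G_\Delta$ be the connected, semisimple subgroup generated by the rank one subgroups of the roots in $\Delta$. It has rank $|\Delta|$, and the coroots of the elements of $\Delta$ span the Lie algebra of a maximal torus $T_\Delta\subseteq T$. Write $W_\Delta$ for its Weyl group.

Fix a set $\Delta$ that consists of all but five of the simple roots, so that
	\begin{equation}\label{eqn:Delta}
	|\Delta|\geq 8\log_2 n-1.
	\end{equation}
The common kernel in $T$ of the roots in $\Delta$ contains a five-dimensional torus, and this torus commutes with $G_\Delta$. By Theorem \ref{thm:Known}(1), it has a four-dimensional subtorus $S$ with a fixed point. Let $Y$ be a component of $M^S$. Then $Y$ is rationally standard by Theorem \ref{thm:Known}(3), and its codimension is positive and even. Since $G_\Delta$ is connected and commutes with $S$, it preserves $Y$.

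\begin{lemma}\label{lem:Components}
Let $\Delta'\subseteq\Delta$, and let $x\in Y$ be fixed by $T_{\Delta'}$. The $W_{\Delta'}$--orbit of every weight of $T_{\Delta'}$ at $x$ has at most $n\sum b_{2i}(Y)$ elements.
\end{lemma}

\begin{proof}
The weights are constant along each component of $Y^{T_{\Delta'}}$. By Conner's theorem, at most $n\sum b_{2i}(Y)$ distinct linear forms occur as weights at points of $Y^{T_{\Delta'}}$. Let $w\in W_{\Delta'}$ be represented by an element $g\in G_{\Delta'}$ that normalizes $T_{\Delta'}$. Then $gx$ lies in $Y^{T_{\Delta'}}$, and the differential of $g$ maps the $\lambda$--weight space at $x$ onto the $w\lambda$--weight space at $gx$. Hence the whole orbit of $\lambda$ is among these linear forms.
\end{proof}

In even dimensions, this already suffices.

\begin{lemma}
Theorem \ref{thm:SmallOrbits} holds if $n$ is even.
\end{lemma}

\begin{proof}
Here $Y$ is rationally standard of even dimension at most $n-2$. Hence $\chi(Y)>0$ and $\sum b_{2i}(Y)\leq n/2$. The first inequality gives a point $x\in Y^{T_\Delta}$. By the second and Lemma \ref{lem:Components}, the orbits of the weights at $x$ have at most $n^2/2$ elements. Take $K=G_\Delta$ and $L=2\log_2 n-1$. Then $\rank(K)\geq 4L+3$ by \eqref{eqn:Delta}.
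\end{proof}

In odd dimensions, $T_\Delta$ may have no fixed point, and we pass to a smaller group.

\begin{lemma}
Theorem \ref{thm:SmallOrbits} holds if $n$ is odd.
\end{lemma}

\begin{proof}
Now $Y$ is a rational sphere of odd dimension at most $n-2$. We claim that there is a subset $\Delta'\subseteq\Delta$ with $|\Delta'|\geq|\Delta|-\log_2 n$ such that $T_{\Delta'}$ has a fixed point in $Y$.

If $Y^{T_\Delta}$ is nonempty, take $\Delta'=\Delta$. Otherwise Borel's formula reads
	\[\dim Y+1=\sum_H\left(\dim Y^H+1\right),\]
where $H$ runs over the subtori of codimension one in $T_\Delta$. Every nonempty $Y^H$ has odd dimension and so contributes at least two. Hence the set $\mathcal H$ of those $H$ with $Y^H\neq\emptyset$ is nonempty and has at most $n/2$ elements. It is invariant under $W_\Delta$, since $G_\Delta$ acts on $Y$.

Choose a linear form $\lambda$ whose kernel is the Lie algebra of a member of $\mathcal H$. Every element of $W_\Delta\lambda$ has the same property. A line through the origin contains at most two elements of this orbit, because $W_\Delta$ preserves an inner product. Hence $|W_\Delta\lambda|\leq n$. By Lemma \ref{lem:Entropy}, some $\mu\in W_\Delta\lambda$ vanishes on all but at most $\log_2 n$ of the simple coroots of $G_\Delta$. Let $\Delta'$ consist of the roots in $\Delta$ on whose coroots $\mu$ vanishes. Then $T_{\Delta'}$ is contained in a member of $\mathcal H$, and the claim follows.

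Take $K=G_{\Delta'}$, $x\in Y^{T_{\Delta'}}$, and $L=\log_2 n$. Since $\sum b_{2i}(Y)=1$, Lemma \ref{lem:Components} gives the bound on the orbits. Finally, \eqref{eqn:Delta} and $n\geq 3$ imply
	\[\rank(K)\geq 7\log_2 n-1\geq 4L+3.\qedhere\]
\end{proof}

The two lemmas prove Theorem \ref{thm:SmallOrbits}. For odd $n$, the argument only requires $\rank(G)\geq 5\log_2 n+8$.

\begin{proof}[Proof of Theorem \ref{thm:Semisimple}]
Choose $K$, $x$, and $L$ as in Theorem \ref{thm:SmallOrbits}, and let $\Omega_0$ be the multiset of weights of $T_K$ at $x$. We define coroots $\xi_1,\ldots,\xi_4$ of $K$ and multisets $\Omega_0\supseteq\cdots\supseteq\Omega_4$ recursively. For $1\leq j\leq 4$, apply Corollary \ref{cor:Coroot} to $\Omega_{j-1}$ and the span of $\xi_1,\ldots,\xi_{j-1}$. Call the resulting coroot $\xi_j$, and let $\Omega_j$ consist of the elements of $\Omega_{j-1}$ that vanish on it. Then the $\xi_j$ are linearly independent, and $|\Omega_j|\geq\frac34|\Omega_{j-1}|$.

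Each coroot generates a circle, so $\xi_1,\ldots,\xi_j$ span the Lie algebra of a $j$--dimensional torus $T_j\subseteq T_K$. This torus fixes $x$, and $\dim M^{T_j}_x=|\Omega_j|$. Since $T_K\subseteq T$ acts isometrically and almost effectively, Corollary \ref{cor:Criterion} shows that $M$ is rationally standard.
\end{proof}

\smallskip\section{Proof of Corollary C}\bigskip

The identity component of the isometry group is compact, so it is finitely covered by the product of a torus and a compact, connected, semisimple group $G$. Set $\sigma=8\log_2 n+4$. By Theorem \ref{thm:Semisimple}, $\rank(G)<\sigma$.

A simple group of rank $s$ has dimension at most $s(2s+1)$ if it is classical and at most $31s$ if it is exceptional. Since $M$ is not a two-sphere, we have $n\geq3$, and hence $2\sigma+1>31$. Each simple factor of $G$ of rank $s$ therefore has dimension at most $s(2\sigma+1)$. Adding over the factors gives $\dim(G)<\sigma(2\sigma+1)$, as claimed.

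\bigskip\section{Proof of Theorem D}\label{sec:Torus}\bigskip

Fix $p$ and $r$, and let $\Z_{(p)}$ be the ring of rational numbers with denominator prime to $p$. For a finite family $X$ of vectors with entries in $\Z_{(p)}$, let $\rk_0X$ be its rank over $\Q$, and let $\rk_pX$ be the rank of its reduction modulo $p$. We call
	\[\delta(X)=\rk_0X-\rk_pX\geq 0\]
the \emph{defect} of $X$, and we use the same notation for matrices. Theorem \ref{thm:Torus} follows from a statement in linear algebra.

\begin{theorem}\label{thm:Weights}
If $d$ is sufficiently large in terms of $p$ and $r$, then the following holds. Suppose $\lambda_1,\ldots,\lambda_m$ generate $\Z^d$ and every subfamily has defect at most $r$. Then at least $3m/4$ of the $\lambda_j$ lie in a common subspace of $\Q^d$ of codimension four.
\end{theorem}

Related results for codes and matroids over finite fields are due to Nelson--van Zwam \cite{NvZ} and Davies--Hatzel--Knauer--McCarty--Ueckerdt \cite{DHKMU}. The idea of applying Vapnik--Chervonenkis theory to a matrix in standard form appears in the latter paper.

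Say that a set $J$ of columns of a matrix over $\Z_{(p)}$ is \emph{shattered} if one can choose two distinct residues modulo $p$ for each column in $J$ so that all $2^{|J|}$ combinations of these residues occur in the rows. We use Natarajan's lemma (see \cite{Nat} or \cite[Lemma 29.4]{SB}): if a matrix has at most $k$ columns and no set of $D$ columns is shattered, then it has at most $(p^2k)^D$ distinct rows modulo $p$.

The proof of the next lemma uses a configuration due to Lazarson \cite{Laz}, which for $p=2$ is the Fano plane.

\begin{lemma}\label{lem:Shatter}
Let $A$ be a matrix over $\Z_{(p)}$ all of whose submatrices have defect at most $r$. Then no set of $D=(p+2)(r+1)$ columns of $A$ is shattered.
\end{lemma}

\begin{proof}
Suppose that $D$ columns are shattered, and discard the others. After multiplying the columns by units, we may assume that the two residues chosen for each column differ by one. Write $e_I=\sum_{i\in I}e_i$ for $I\subseteq\{1,\ldots,D\}$, where the $e_i$ are the standard basis vectors. Then there are rows $a_I\in\Z_{(p)}^D$ such that
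	\[a_I\equiv a_\emptyset+e_I \pmod p.\]
Call a set $X$ of rows admissible if $a_\emptyset\in X$ and $\rk_pX\leq 1+(p+1)\delta(X)$. The set $\{a_\emptyset\}$ is admissible. Choose an admissible set $X$ of maximal defect, and let $V\subseteq\Q^D$ be its span. Then
	\[\dim V=\rk_pX+\delta(X)\leq 1+(p+2)r=D-(p+1).\]
Hence $\Lambda=\Z_{(p)}^D/(V\cap\Z_{(p)}^D)$ is a free module of rank at least $p+1$. Choose a set $P$ of $p+1$ indices such that the images of the $e_i$ with $i\in P$ are linearly independent in $\Lambda/p\Lambda$. For $I\subseteq P$, let $v_I\in\Lambda$ be the image of $a_I$. Since $a_\emptyset\in V$, the vectors $v_I$ and $e_I$ have the same image in $\Lambda/p\Lambda$.

We claim that every collection $\mathcal I$ of subsets of $P$ satisfies
	\begin{equation}\label{eqn:Ranks}
	\rk_0\{v_I : I\in\mathcal I\}\leq\rk_p\{e_I : I\in\mathcal I\}.
	\end{equation}
Indeed, adding the rows $a_I$ with $I\in\mathcal I$ to $X$ raises $\rk_0$ by the left-hand side. It raises $\rk_p$ by at most the right-hand side, which is at most $p+1$. If \eqref{eqn:Ranks} failed, the enlarged set would be admissible and would have larger defect.

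The vectors $v_i=v_{\{i\}}$ with $i\in P$ are independent modulo $p$, so they extend to a basis of $\Lambda$. By \eqref{eqn:Ranks}, each $v_I$ is a linear combination of the $v_i$ with $i\in I$. The coefficients lie in $\Z_{(p)}$ and are congruent to one modulo $p$. In particular, $v_P=\sum c_jv_j$ with all $c_j\neq 0$.

Now fix $i\in P$, and apply \eqref{eqn:Ranks} to the three sets $P$, $\{i\}$, and $P\setminus\{i\}$. This shows that $v_{P\setminus\{i\}}$ lies in the plane spanned by $v_P$ and $v_i$. As it is nonzero and does not involve $v_i$, it is a nonzero multiple of $\sum_{j\neq i}c_jv_j$. The square matrix of size $p+1$ with zeros on the diagonal and ones elsewhere has determinant $\pm p$. Hence the $p+1$ vectors $v_{P\setminus\{i\}}$ are independent over $\Q$, whereas the vectors $e_{P\setminus\{i\}}$ are dependent modulo $p$. This contradicts \eqref{eqn:Ranks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Weights}]
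After reordering, we may assume that $\lambda_1,\ldots,\lambda_d$ form a basis modulo $p$, and hence a basis of $\Z_{(p)}^d$. Let $A$ be the $d\times m$ matrix whose $j$--th column lists the coordinates of $\lambda_j$ in this basis.

Consider the submatrix of $A$ with rows $I$ and columns $J$. Over both $\Q$ and $\F_p$, its rank is $d-|I|$ less than the rank of the family that consists of the $\lambda_j$ with $j\in J$ and the basis vectors $\lambda_i$ with $i\notin I$. Hence every submatrix has defect at most $r$, and Lemma \ref{lem:Shatter} applies to $A$.

Set $q=r+5$, $D=(p+2)(r+1)$, and $k=\lceil q\log_{4/3}d\rceil$. Since $k$ grows logarithmically in $d$, we may assume that
	\begin{equation}\label{eqn:Large}
	d>(q-1)(p^2k)^D.
	\end{equation}
We say that a set of rows \emph{agrees} in a column if its entries in that column are all congruent modulo $p$. Call a set of $q$ rows bad if it agrees in fewer than $3m/4$ columns. Choose $k$ columns independently and uniformly at random. A given bad set agrees in all of them with probability less than $(3/4)^k\leq d^{-q}$, and there are at most $d^q$ bad sets. We can therefore fix at most $k$ columns such that no bad set agrees in all of them.

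By Natarajan's lemma, the restrictions of the rows to these columns take at most $(p^2k)^D$ values modulo $p$. By \eqref{eqn:Large}, some set of $q$ rows agrees in all of the chosen columns. This set is not bad, so it agrees in a set $J$ of at least $3m/4$ columns of $A$. Modulo $p$, the columns in $J$ satisfy $q-1$ independent linear equations. Hence
	\[\rk_0\{\lambda_j : j\in J\}\leq\rk_p\{\lambda_j : j\in J\}+r\leq d-(q-1)+r=d-4.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Torus}]
Choose $d(p,r)$ so that Theorem \ref{thm:Weights} holds for all $d\geq d(p,r)-1$. Let $T$ be the torus acting on $M^n$. By Theorem \ref{thm:Known}(1), there is a point $x$ such that the identity component $T'$ of the isotropy group $T_x$ has dimension $d\geq d(p,r)-1$. Decompose the tangent space at $x$ under $T'$ as
	\[E_0\oplus E_1\oplus\cdots\oplus E_m,\]
where $E_0$ is the fixed subspace and $E_j$ is a plane rotated by a nontrivial character $\lambda_j\in\mathrm{Hom}(T',\s^1)\cong\Z^d$. The representation is faithful, so the $\lambda_j$ generate $\Z^d$.

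We claim that every subfamily $X$ of the $\lambda_j$ has defect at most $r$. Adding a character outside the rational span of $X$ does not decrease the defect, so we may assume $\rk_0X=d$. The common kernel $\Gamma\subseteq T'$ of the characters in $X$ is then finite, and its $p$--rank is $d-\rk_pX=\delta(X)$. Choose a short vector $v$ whose nonzero components lie exactly in the planes $E_j$ that correspond to $X$. It is normal to the $T$--orbit of $x$, since the tangent space of this orbit lies in $E_0$. By the slice theorem, the isotropy group of $\exp_x(v)$ is the stabilizer of $v$ in $T_x$. This group meets $T'$ in $\Gamma$, and $T'$ has finite index in $T_x$. It is therefore a finite isotropy group that contains $\Gamma$. By assumption, $\delta(X)\leq r$.

Theorem \ref{thm:Weights} now provides a four-dimensional subtorus $S\subseteq T'$ on which at least $3m/4$ of the $\lambda_j$ are trivial. The codimension of $M^S_x$ is at most $2(m/4)\leq n/4$. By Corollary \ref{cor:Criterion} with $l=1$, the manifold $M$ is rationally standard.
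\end{proof}

\end{document}
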